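\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{lm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{co}{Corollary}
\newcommand{\der}{{\rm d}}
\newcommand{\qi}{{\bf i}}
\newcommand{\qj}{{\bf j}}
\newcommand{\qk}{{\bf k}}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cW}{{\cal W}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{Monge equations and smooth generalized hexagons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct real analytic compact connected generalized hexagons which are not Moufang. Their points form the 5-dimensional quadric. Their lines are the singular curves of a $(2,3,5)$ distribution, that is, of a Monge equation $z'=F(x,y,y',y'',z)$ with $F_{y''y''}\neq0$. The distributions are explicit ${\bf SO}(3)$-invariant deformations of the flat one. They depend on an arbitrary small function of one variable, and all their singular curves are closed. For every small nonzero polynomial the hexagon is not Moufang and the associated conformal metric of signature $(3,2)$ is not flat. Uncountably many of these smooth hexagons are pairwise nonisomorphic.
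\end{abstract}

\section{Introduction}

Generalized polygons were introduced by Tits \cite{Tits} as the geometries of simple groups of rank two. The generalized 3-gons are the projective planes, and the split group $G_2$ acts on a generalized 6-gon, the split Cayley hexagon. Knarr \cite{Knarr} and Kramer \cite{Kramer} proved that a compact connected generalized $n$-gon of finite dimension has $n=3$, $4$ or $6$. For each of these values there are Moufang polygons, which come from simple Lie groups. It is natural to ask if there are any others.

For $n=3$ and $n=4$ there are many, and they can be smooth. Smooth non-Moufang planes were found by Otte \cite{Otte} and real analytic ones by Immervoll \cite{Imm}. Non-Moufang quadrangles arise from the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{Thor}. For $n=6$ Kramer recorded in 1994, in the introduction to \cite{Kramer}, that no non-Moufang example was known, and we know of none in the later literature. The known results point towards rigidity. A compact connected hexagon is Moufang if its group of topological automorphisms is transitive on flags \cite{GKK}, or even on points \cite{Kramer}. Holomorphic polygons are Moufang \cite{Kramer2}. Isoparametric hypersurfaces with six simple principal curvatures are homogeneous \cite{DN}. The aim of this paper is to show that non-Moufang compact connected hexagons nevertheless exist, and that they can be real analytic.

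The idea comes from the geometry of differential equations. Cartan \cite{Cartan} showed that an equation
\begin{equation}
z'=F(x,y,y',y'',z),\qquad F_{y''y''}\neq0,\label{monge}
\end{equation}
defines a curved version of the $G_2$-homogeneous quadric. Nurowski \cite{Nur} showed that this geometry is a conformal geometry of signature $(3,2)$. In the flat case the lines of the split Cayley hexagon are a distinguished family of null curves, the singular curves of the equation. This family exists for every equation (\ref{monge}), and at small scales it has the incidence pattern of the flat model. So we deform the equation and let it supply the lines. The difficulty is global: after a general deformation the lines do not close.

Section 2 recalls the definitions and describes the singular curves by means of a single 1-form, which is built from null covectors of the conformal metric.

In Section 3 we deform this 1-form by the explicit formula (\ref{thetaf}). The deformation contains an odd function of one variable, and oddness makes all the singular curves close (Theorem 1). This is the device by which Zoll obtained surfaces of revolution with closed geodesics \cite[Ch.~4]{Besse}. Our coordinates on the flat model are those used for rolling balls in \cite{BM,BH}.

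In Section 4 we verify the axioms of a generalized hexagon for small deformations (Theorem 2). The main tool is the Jacobi curve of a singular curve, a projective curve studied by Agrachev and Zelenko \cite{AZ,Zel}. We combine it with the manifolds of galleries used in \cite{Knarr,Kramer}. Transversality criteria for smooth planes and quadrangles were given in \cite{BI}. Polygons made of singular curves of the flat equation were studied in \cite{BHL}.

Section 5 contains the main result, Theorem 3: the hexagons given by nonzero polynomials are not Moufang. The reason is that one of their lines has an algebraic Jacobi curve and another has a transcendental one. Theorem 4 shows that we obtain uncountably many smooth hexagons. All our examples have circles as point rows and pencils; we say nothing about hexagons of higher dimension.

\section{Generalized hexagons and Monge equations}

\subsection{Smooth hexagons}

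Consider a set of points $\cP$, a set of lines $\cL$ and a set of flags $\cF\subset\cP\times\cL$. They form a bipartite graph with vertices $\cP\cup\cL$ and edges $\cF$. The set of neighbours of a vertex is its {\it panel}. It is called a point row if the vertex is a line, and a pencil if the vertex is a point. A {\it walk} is a sequence of vertices $(x_0,\dots,x_k)$ in which consecutive terms are neighbours. It {\it stammers} if $x_{i}=x_{i+2}$ for some $i$.

The graph is a {\it generalized hexagon} if it has diameter 6 and girth 12, and every panel has at least three elements. A point and a line at distance 5 are then joined by a unique walk of length 5. We call a hexagon {\it smooth} if
\begin{itemize}
\item $\cP$ and $\cL$ are closed connected manifolds,
\item $\cF$ is a closed submanifold of $\cP\times\cL$ which fibres over both factors,
\item the walk joining two vertices at distance 5 depends smoothly on its ends.
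\end{itemize}
Real analytic hexagons are defined in the same way. A smooth hexagon is, in particular, a compact connected topological hexagon in the sense of \cite{Kramer}.

Let $(x_0,\dots,x_6)$ be a nonstammering walk. A {\it root elation} for this walk is an automorphism which fixes the panels of $x_1,\dots,x_5$ elementwise. The hexagon is {\it Moufang} if, for every such walk, the root elations are transitive on the neighbours of $x_0$ other than $x_1$ (see \cite{VM}). In that case the group generated by the root elations is transitive on flags. Indeed, the stabilizer of each vertex is transitive on its panel, and the graph is connected.

\subsection{Singular curves of a Monge equation}

On the space with coordinates $(x,y,y',y'',z)$ the solutions of (\ref{monge}) are tangent to a rank 2 distribution $D$. Its successive brackets have ranks 3 and 5. Conversely, every such $(2,3,5)$ distribution is locally of this form (see \cite[Sec.~2.1]{Willse}).

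Cartan's solution of the equivalence problem gives forms $\theta^1,\dots,\theta^5$ on a bundle over the manifold, such that $D$ is annihilated by $\theta^1,\theta^2,\theta^3$ and $[D,D]$ by $\theta^1,\theta^2$. By \cite[Sec.~5.3]{Nur} the bilinear form
\begin{equation}
G=2\theta^1\theta^5-2\theta^2\theta^4+\tfrac43(\theta^3)^2\label{metric}
\end{equation}
descends to a conformal metric, whose normal conformal connection reduces to Cartan's $G_2$ connection. If $G$ is conformally flat, then $D$ is locally equivalent to the distribution of the Hilbert equation $z'=(y'')^2$.

By (\ref{metric}) the plane $D$ is totally null, and $G$ identifies it with the annihilator of $[D,D]$. Thus the 6-dimensional bundle of directions in $D$ carries a 1-form $\theta$, given up to scale: it is the null covector dual to the direction. The restriction of $\der\theta$ to $\ker\theta$ has a 1-dimensional kernel. The integral curves of this kernel project to the {\it singular} (abnormal, rigid) curves of $D$ \cite{BrH,Zel}. One such curve passes through each point in each direction of $D$.

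So the bundle of directions has two foliations by curves, one by the fibres and one by the characteristics of $\theta$. They will be the pencils and the point rows of our hexagons. We will prescribe $\theta$ rather than $F$.

\section{Monge equations with closed singular curves}

\subsection{The flat model}

Let $M=S^3\times S^3$ be the group of pairs $m=(a,b)$ of unit quaternions. A pair $(\xi,\eta)$ of imaginary quaternions denotes the left invariant vector field with flow $(ae^{t\xi},be^{t\eta})$. The flow of a vector field $X$ is written $X^t$. We put
$$
V=\tfrac12(\qi,\qi),\qquad E_0=\tfrac12(\qk,3\qk),\qquad Y=(\qk,-\qk),
$$
and we define a left invariant 1-form by
$$
\theta_0(\xi,\eta)=\langle3\xi-\eta,\qk\rangle .
$$

Let $\Gamma$ be the group of order 8 generated by $(\qi,\qi)$ and $(\qk,-\qk)$, acting on $M$ from the right. The generators act as $V^\pi$ and $E_0^\pi$. The flows $V^t$ and $E_0^t$ belong to $\Gamma$ only for $t\in\pi\Z$, and $\Gamma$ preserves $V$, $E_0$ and $\theta_0$ up to sign. Hence $\cF=M/\Gamma$ has two circle fibrations
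$$
\varpi:\cF\to\cP,\qquad\varpi_0:\cF\to\cL,
$$
with fibres tangent to $V$ and $E_0$ respectively. We use the same letters for their lifts to $M$. The map $(\varpi,\varpi_0)$ embeds $\cF$ in $\cP\times\cL$. The resulting geometry $H_0$ is the real split Cayley hexagon, and $\cP$ is the quadric $(S^2\times S^3)/\pm1$; see the Appendix.

We need the functions
$$
Q=\bar ba=q_0+q_1\qi+q_2\qj+q_3\qk,\qquad r=q_1^2+q_2^2,\qquad
\lambda=3a\qk\bar a-b\qk\bar b .
$$
Since $\langle Q\qk\bar Q,\qk\rangle=1-2r$, we have $|\lambda|^2=4+12r$.

For imaginary $\xi$ let $K_\xi$ be the generator of $(a,b)\mapsto(e^{t\xi}a,e^{t\xi}b)$. It commutes with the left invariant fields and preserves $\theta_0$ and $Q$. Moreover $\theta_0(K_\xi)=\langle\xi,\lambda\rangle$. Let $R$ be the vector field
$$
R(m)=K_{\lambda(m)}(m).
$$
The fields $E_0$, $Y$, $R$ annihilate $\lambda$, and so they commute with each other. The derivative of $Q$ along $(\xi,\eta)$ is $Q\xi-\eta Q$, which gives the following table of derivatives:
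\begin{equation}
\begin{array}{c|cccc}
&q_0&q_1&q_2&q_3\\ \hline
V&0&0&q_3&-q_2\\
E_0&q_3&2q_2&-2q_1&-q_0\\
Y&-2q_3&0&0&2q_0\\
R&0&0&0&0
\end{array}\label{table}
\end{equation}
The values of $\theta_0$ are
\begin{equation}
\theta_0(V)=\theta_0(E_0)=0,\qquad\theta_0(Y)=4,\qquad\theta_0(R)=4+12r.\label{val}
\end{equation}
The form $\theta_0$ is invariant under $E_0$, $Y$ and $K_\xi$. Cartan's formula for the Lie derivative therefore gives
\begin{equation}
\iota_{E_0}\der\theta_0=\iota_Y\der\theta_0=0,\qquad
\iota_R\der\theta_0=-\langle\lambda,\der\lambda\rangle=-6\,\der r.\label{contr}
\end{equation}
Finally, the flow of $V$ rotates the $(\qj,\qk)$ planes with unit speed. So each of
\begin{equation}
E_0,\quad Y,\quad\theta_0,\quad q_2,\quad\lambda,\quad R\label{weight}
\end{equation}
is multiplied by $-1$ when the Lie derivative $L_V$ is applied twice.

\subsection{The deformation}

Take $\varphi\in C^\infty[0,1]$ and let $f=q_1\varphi(q_1^2)$. We define
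\begin{eqnarray}
\theta&=&\theta_0+6f\,q_2\,\der q_1,\label{thetaf}\\
E&=&E_0+f\,\big[(1+3q_1^2)Y-R\big].\label{Ef}
\end{eqnarray}

\begin{lm}
For every $\varphi$ we have
\begin{equation}
\theta(V)=\theta(E)=0,\qquad\iota_E\der\theta=0,\qquad
L_V^2E=-E,\qquad L_V^2\theta=-\theta.\label{ids}
\end{equation}
\end{lm}

\pf Since $Vq_1=0$, we have $\theta(V)=0$, and the last two identities follow from (\ref{weight}). By (\ref{table}) and (\ref{val}),
$$
\theta(E)=12fq_2^2+f\big[4(1+3q_1^2)-4-12r\big]=0 .
$$
Next, $\der\theta=\der\theta_0+6f\,\der q_2\wedge\der q_1$. The contraction of $\der q_2\wedge\der q_1$ with $E_0$ is $-\der r$, and its contractions with $Y$ and $R$ vanish. So (\ref{contr}) gives $\iota_E\der\theta=-6f\der r+6f\der r=0$. \epf

The flow of $E$ can be integrated. Put
\begin{equation}
u=-\frac12\int_0^{q_2}\varphi(r-s^2)\,\der s,\qquad
w=-\frac12\int_0^{q_2}\varphi(r-s^2)\,(1+3r-3s^2)\,\der s .\label{uw}
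\end{equation}
These are smooth functions of $(q_1,q_2)$, odd in $q_2$. Since $E_0r=0$ and $E_0q_2=-2q_1$, they satisfy
$$
E_0u=f,\qquad E_0w=(1+3q_1^2)f .
$$
This is the place where $f$ has to be odd in $q_1$. Now define $\Phi(m)=Y^{w(m)}R^{-u(m)}m$, or explicitly
\begin{equation}
\Phi(a,b)=\big(e^{-u\lambda}\,a\,e^{w\qk},\;e^{-u\lambda}\,b\,e^{-w\qk}\big).\label{Phi}
\end{equation}
This map preserves $q_1,q_2$ and $\lambda$. It is a diffeomorphism, whose inverse is obtained by changing the signs of $u$ and $w$. Since $E_0,Y,R$ commute, differentiation of $\Phi(E_0^tm)$ with respect to $t$ gives
$$
\Phi_*E_0=E .
$$
The element $(\qk,-\qk)$ of $\Gamma$ preserves $q_1,q_2,\lambda$. The element $(\qi,\qi)$ preserves $q_1$ and changes the signs of $q_2,\lambda,u,w$. Hence $\Phi$ commutes with $\Gamma$, and $\Gamma$ preserves $E$ and $\theta$ up to sign. It follows that $E^\pi$ is the right translation by $(\qk,-\qk)$, and that
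$$
\varpi_\varphi=\varpi_0\circ\Phi^{-1}:\cF\to\cL
$$
is a circle fibration with fibres tangent to $E$.

We let $H_\varphi$ be the geometry with points $\cP$, lines $\cL$ and flags $(\varpi,\varpi_\varphi)(\cF)$. The group ${\bf SO}(3)$ acts on it by $(a,b)\mapsto(ca,cb)$, since this action commutes with $\Phi$.

All these objects depend continuously on $\varphi$ in the $C^\infty$ topology. From now on $\varphi$ lies in a convex neighbourhood $U$ of $0$ in $C^\infty[0,1]$. We take $U$ so small that $(\varpi,\varpi_\varphi)$ is an embedding, that $\theta$ has no zeros, and that the fields
$$
V,\quad E,\quad X_3=[V,E],\quad X_4=[E,X_3],\quad X_5=[E,X_4],\quad X_6=[V,X_5]
$$
form a frame. This is possible because for $\varphi=0$ the last four are
$$
-\tfrac12(\qj,3\qj),\qquad\tfrac12(\qi,9\qi),\qquad\tfrac12(\qj,27\qj),\qquad\tfrac12(\qk,27\qk).
$$
We will shrink $U$ once more in Lemma 2.

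By (\ref{ids}) we have $L_E\theta=0$, so $\ker\theta$ is stable under brackets with $E$. Therefore
\begin{equation}
\ker\theta=\langle V,E,X_3,X_4,X_5\rangle.\label{ker1}
\end{equation}
Put $\theta^*=L_V\theta$. For a section $X$ of $\ker\theta$ we have $\theta^*(X)=-\theta([V,X])$. Now $[V,X_3]=-E$, and the Jacobi identity gives $[V,X_4]=0$, while $\theta(X_6)\neq0$. Hence
\begin{equation}
\ker\theta\cap\ker\theta^*=\langle V,E,X_3,X_4\rangle.\label{ker2}
\end{equation}
The last two identities in (\ref{ids}) integrate to
\begin{equation}
(V^s)^*E=\cos s\,E+\sin s\,X_3,\qquad(V^s)^*\theta=\cos s\,\theta+\sin s\,\theta^*.\label{rot}
\end{equation}

Thus $\langle V,E,X_3\rangle$ is the preimage of a rank 2 distribution $D_\varphi$ on $\cP$, and the direction of $E$ identifies $\cF$ with the bundle of directions in $D_\varphi$. The preimage of $[D_\varphi,D_\varphi]$ is (\ref{ker2}). The preimage of the next bracket contains $X_5$ and is $V$-invariant, so it contains $X_6$ too. By (\ref{ker2}) and (\ref{rot}) the covectors $\theta$ along a fibre of $\varpi$ run through all the directions in the annihilator of $[D_\varphi,D_\varphi]$. So $\theta$ is the form of Section 2.2, and $E$ is its characteristic. We have proved the following.

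\begin{thm}
For $\varphi\in U$ the distribution $D_\varphi$ on the quadric $\cP$ is a $(2,3,5)$ distribution. All its singular curves are closed, and they are the point rows of $H_\varphi$.
\end{thm}

\noindent{\bf Example 1}\\
For a constant $\varphi=\varepsilon$ we have $\theta=\theta_0+6\varepsilon q_1q_2\der q_1$, and $\Phi$ is given by (\ref{Phi}) with
$$
u=-\tfrac12\varepsilon q_2,\qquad w=-\tfrac12\varepsilon q_2(1+3q_1^2+2q_2^2).
$$
By Theorem 3 below, for small $\varepsilon\neq0$ this already gives a non-Moufang hexagon.

\section{The hexagon axioms}

\subsection{Jacobi curves}

Let $N$ be a line. For each point of $N$, the pencil of that point is a curve in $\cL$ passing through $N$. The tangents of these curves at $N$ form the {\it Jacobi curve}
$$
\cJ_N\subset{\bf P}(T_N\cL).
$$
The definition shows that a smooth isomorphism carries Jacobi curves to Jacobi curves by projective maps.

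Choose $m\in M$ with $\varpi_\varphi(m)=N$ and identify $T_N\cL$ with $T_mM/\R E$. Then $\cJ_N$ is parametrized by
$$
\gamma_m(t)=(\der E^t)^{-1}V(E^tm)\quad{\rm mod}\ E .
$$
Differentiation in $t$ amounts to taking the bracket with $E$. Hence $\gamma_m,\gamma_m',\gamma_m'',\gamma_m'''$ at time $t$ are the pullbacks of $V,-X_3,-X_4,-X_5$ from $E^tm$. By (\ref{ker1}) they form a basis of the 4-dimensional space $\ker\theta_m/\R E$. The translation $E^\pi$ reverses $V$, so
\begin{equation}
\gamma_m(t+\pi)=-\gamma_m(t).\label{anti}
\end{equation}
For $\varphi=0$ we get $\gamma_m(t)=\frac12(e^{t\qk}\qi,e^{3t\qk}\qi)$, with components $\cos t$, $\sin t$, $\cos3t$, $\sin3t$. In a suitable basis this is the twisted cubic
\begin{equation}
(\cos^3t,\ \cos^2t\sin t,\ \cos t\sin^2t,\ \sin^3t).\label{cubic}
\end{equation}

\begin{lm}
If $U$ is small enough, then for all $\varphi\in U$, $m\in M$ and $t\notin\pi\Z$:
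\begin{itemize}
\item[a)] $\gamma_m(0),\gamma_m'(0),\gamma_m(t),\gamma_m'(t)$ are linearly independent;
\item[b)] $\gamma_m(0),\gamma_m'(0),\gamma_m''(0),\gamma_m(t)$ are linearly independent.
\end{itemize}
\end{lm}

\pf Let $\Delta_a(m,t)$ and $\Delta_b(m,t)$ be the determinants of these quadruples in the basis $\gamma_m(0),\dots,\gamma_m'''(0)$. By Taylor's formula $\Delta_a=t^4/12+O(t^5)$ and $\Delta_b=t^3/6+O(t^4)$. By (\ref{anti}) the quotients
$$
\Delta_a/\sin^4t,\qquad\Delta_b/\sin^3t
$$
extend to smooth functions on the compact manifold $M\times\R/\pi\Z$. They depend continuously on $\varphi$. For $\varphi=0$ they are nonzero constants, as one reads off from (\ref{cubic}). So they have no zeros for small $\varphi$. \epf

\subsection{Walks of length five}

Fix a line $N$ and let $\cW_N$ be the set of all walks $(N,p_0,N_1,p_1,N_2,p_2)$ in $H_\varphi$. It is an iterated circle bundle, hence a closed 5-manifold. The nonstammering walks are open and dense in it. Let $e:\cW_N\to\cP$ send a walk to its end $p_2$.

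\begin{lm}
The map $e$ is a local diffeomorphism at every nonstammering walk.
\end{lm}

\pf Choose $m$ over $N$ and put
$$
m_0=E^{t_0}m,\quad m_1=V^{s_1}m_0,\quad m_2=E^{t_1}m_1,\quad m_3=V^{s_2}m_2,\quad m_4=E^{t_2}m_3 .
$$
The points $m_0,\dots,m_4$ represent the five flags of a walk. The numbers $(t_0,s_1,t_1,s_2,t_2)$ are local coordinates on $\cW_N$, and $e=\varpi(m_4)$. The walk is nonstammering exactly when none of $s_1,t_1,s_2,t_2$ lies in $\pi\Z$. We have to show that the vectors
$$
E(m_0),\quad V(m_1),\quad E(m_1),\quad V(m_2),\quad E(m_3),\quad V(m_4)
$$
become a basis when they are carried to one point by the four flows which join $m_0,\dots,m_4$. The first five of them give the partial derivatives of $m_4$, and the last one spans $\ker\der\varpi$.

By (\ref{rot}) and $\sin s_1\neq0$, the first three vectors span $\langle V,E,X_3\rangle$ at $m_1$. Carried to $m_2$, this space is spanned by $E$, $\gamma_{m_2}(-t_1)$ and $\gamma_{m_2}'(-t_1)$. By (\ref{rot}) and $\sin s_2\neq0$, the fourth and fifth vectors add $\gamma_{m_2}(0)$ and $\gamma_{m_2}'(0)$. By Lemma 2a the first five vectors span $\ker\theta$ at $m_2$. Carried to $m_3$, they span the hyperplane
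\begin{equation}
\ker(\cos s_2\,\theta-\sin s_2\,\theta^*).\label{hyp}
\end{equation}
The sixth vector, carried back to $m_3$, represents $\gamma_{m_3}(t_2)$. It lies in $\ker\theta$. By Lemma 2b it does not lie in the space (\ref{ker2}), so $\theta^*$ does not vanish on it. Since $\sin s_2\neq0$, it is transversal to (\ref{hyp}). \epf

\begin{lm}
Every point is the end of a walk in $\cW_N$. The end of a nonstammering walk is not the end of any other walk in $\cW_N$.
\end{lm}

\pf The ends of the stammering walks are the ends of the walks of length 3 starting at $N$. They form a smooth image of a closed 3-manifold in the connected 5-manifold $\cP$. The complement $\Omega$ of this set is therefore open, dense and connected. By Lemma 3 the map $e^{-1}(\Omega)\to\Omega$ is a proper local diffeomorphism. So all points of $\Omega$ have the same finite number $d$ of preimages.

Replace $\varphi$ by $\tau\varphi\in U$, where $0\le\tau\le1$. The manifolds $\cW_N$ form a fibre bundle over $[0,1]$, and $e$ depends smoothly on $\tau$. A point which lies in $\Omega$ for some $\tau$ lies in $\Omega$ for all nearby $\tau$. It is a regular value, so the number of its preimages is locally constant. Thus $d$ does not depend on $\tau$. Since $H_0$ is a generalized hexagon, $d=1$. The image of $e$ is closed and contains $\Omega$, so it is all of $\cP$.

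Suppose now that two different walks have the same end and that the first one is nonstammering. Choose disjoint open neighbourhoods $A$ and $B$ of them, with $e(A)$ open. The open set $B\cap e^{-1}(e(A))$ is nonempty, so it contains a nonstammering walk. By Lemma 3 the set $e(A)\cap e(B)$ has an interior point. It therefore meets $\Omega$, which contradicts $d=1$. \epf

Lemma 4 excludes cycles of length 4, 6, 8 and 10. Indeed, start at a line of such a cycle and make five steps along it. This walk does not stammer. Its end is reached also by a different walk along the cycle, of length 1, 1, 3 or 5 respectively. If that walk is shorter than 5, we lengthen it by stammering. In each case we contradict the lemma.

Lemma 4 also shows that every point is within distance 5 of every line, so the diameter is at most 6. The panels are circles. Because there are no short cycles, the ends of a nonstammering walk of length 6 are at distance 6. They are joined by a walk of length 6 through each neighbour of either end, which gives cycles of length 12.

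Finally, Lemma 3 and the implicit function theorem show that the walk joining two vertices at distance 5 depends smoothly on them. If $\varphi$ is a polynomial, all our data are real analytic. This establishes the next theorem.

\begin{thm}
For every $\varphi\in U$ the geometry $H_\varphi$ is a smooth generalized hexagon, with 5-dimensional spaces of points and lines. If $\varphi$ is a polynomial, then $H_\varphi$ is real analytic.
\end{thm}

\section{Hexagons which are not Moufang}

In this section $\varphi\in U$ is a polynomial.

\subsection{Two special lines}

The function $r$ is constant along $E$. We compute the Jacobi curves for its two extreme values.

If $r=0$, then $Q$ commutes with $\qk$. So $\lambda=2a\qk\bar a$, $R=(2\qk,2\qk)$ and $Y-R=-2E_0$. We rewrite (\ref{Ef}) as
$$
E=(1-2f)E_0+f\big[(1+3q_1^2)Y-R+2E_0\big].
$$
Both $f$ and the square bracket vanish on $\{r=0\}$. Hence the line fields of $E$ and $E_0$ agree to first order along this set, and their linearized flows agree there modulo $E_0$. Therefore {\it the Jacobi curve of a line with $r=0$ is a twisted cubic}.

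Now take $m=(\qi,1)$, so that $Q=\qi$ and $r=1$. At this point $R=4Y$ and $E=E_0$. So the space $T_mM/\R E$ does not depend on $\varphi$. We denote by $\cJ_\varphi$ the Jacobi curve in its projectivization. Along the orbit $E^tm$ we have
$$
q_0=q_3=0,\qquad q_1=\cos2t,\qquad q_2=-\sin2t,\qquad w=W(q_2),
$$
where, by (\ref{uw}),
$$
W(x)=-\frac12\int_0^x\varphi(1-s^2)(4-3s^2)\,\der s .
$$
The polynomial $W$ determines $\varphi$, and it is nonconstant if $\varphi\neq0$.

Let $\zeta=q_0+\ii q_3$, where $\ii$ is the complex unit. By (\ref{table}) we have $E\zeta=\ii(-1+2Ew)\zeta$ and $V\zeta=-\ii q_2$. Since $\zeta$ vanishes on the orbit, the pullback of $\der\zeta$ from $E^tm$ to $m$ is $e^{\ii(2W(q_2)-t)}\der\zeta$. Hence
$$
\der\zeta(\gamma_m(t))=-\ii q_2\,e^{\ii(t-2W(q_2))}.
$$
The function $\lambda$ is constant along $E$, and $V\lambda=-3a\qj\bar a+b\qj\bar b$. So
$$
|\der\lambda(\gamma_m(t))|^2=10-6\langle Q\qj\bar Q,\qj\rangle=16-12q_2^2 .
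$$
The forms $\der\zeta$ and $\der\lambda$ annihilate $E(m)$. They define two rational functions on ${\bf P}(T_mM/\R E)$,
$$
h_1=-\der\zeta/\overline{\der\zeta},\qquad h_2=|\der\zeta|^2/|\der\lambda|^2,
$$
which do not depend on $\varphi$. On $\cJ_\varphi$, for $\sin2t\neq0$, their values are
\begin{equation}
h_1=\exp\big(2\ii t-4\ii W(-\sin2t)\big),\qquad h_2=\frac{\sin^22t}{16-12\sin^22t}.\label{hh}
\end{equation}

\begin{lm}
If $\varphi\neq0$, then no arc of $\cJ_\varphi$ lies on an algebraic curve. If $\cJ_\varphi=\cJ_{\tilde\varphi}$, then $\varphi=\tilde\varphi$.
\end{lm}

\pf Put $\sigma=e^{2\ii t}$. By (\ref{hh}), $h_2$ is a nonconstant rational function of $\sigma$, and $h_1$ is holomorphic for $\sigma\neq0$. If $W$ is nonconstant, then $h_1$ has an essential singularity at $\sigma=\infty$. On an algebraic curve $h_1$ and $h_2$ would satisfy a nontrivial polynomial relation. Then $h_1$ would be algebraic over ${\mathbb C}(\sigma)$ and would grow at most polynomially at infinity. This is a contradiction.

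Suppose that $\cJ_\varphi=\cJ_{\tilde\varphi}$. Comparing the values of $h_2$ we see that the parameters of a common point satisfy $\tilde t=\pm t+j\pi/2$ modulo $\pi$, with $j\in\{0,1\}$. One of these four possibilities occurs for uncountably many $t$. For this one the corresponding equality of the values of $h_1$ holds identically in $t$, by analyticity. Setting $t=0$ gives $j=0$. The minus sign would make $t$ equal to a periodic function. So $\tilde t=t$, and then $W=\tilde W$. \epf

Consequently, for $\varphi\neq0$ no smooth automorphism of $H_\varphi$ takes a line with $r=0$ to the line through $(\qi,1)$.

\subsection{Root elations}

The Moufang condition concerns abstract automorphisms, so we need the following fact.

\begin{lm}
Every root elation $g$ of a smooth hexagon is a diffeomorphism of $\cP$ and of $\cL$.
\end{lm}

\pf If two vertices are at distance 6, the walks of length 5 give a bijection between their panels. It is a diffeomorphism, by the definition of a smooth hexagon. Compositions of such maps are called projectivities. The panels of any two points, or of any two lines, are related by a projectivity \cite[Sec.~1.6]{Kramer}.

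The elation $g$ fixes one point row and one pencil elementwise. Let $\rho$ be a projectivity from the fixed panel of the appropriate type to a given panel. Then $g\rho g^{-1}$ is also a projectivity, and on the given panel $g$ equals $(g\rho g^{-1})\circ\rho^{-1}$. Thus $g$ is smooth on every panel.

We now use the coordinates of \cite[Prop.~1.7.2]{Kramer}. Given a 12-cycle and one of its vertices, the set of vertices at distance 6 from that vertex is in bijection with a product of five punctured panels of vertices of the cycle. This bijection and its inverse are composed of operations of joining vertices at distance 5, and they are natural under automorphisms. In a smooth hexagon they are therefore smooth charts, and these charts cover $\cP$ and $\cL$. In the charts of a cycle and of its image, $g$ is the product of its restrictions to five panels. So $g$ is smooth, and the same holds for $g^{-1}$. \epf

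If $H_\varphi$ were Moufang, then by Lemma 6 and Section 2.1 its smooth automorphisms would be transitive on lines. We have seen that they are not. Together with Theorem 2 this gives our main result.

\begin{thm}
For every nonzero polynomial $\varphi\in U$ the geometry $H_\varphi$ is a real analytic compact connected generalized hexagon which is not Moufang. In particular, it is not isomorphic, even as an abstract geometry, to a split Cayley hexagon or to the dual of one. It admits ${\bf SO}(3)$ as a group of automorphisms.
\end{thm}

The failure of the Moufang condition is visible in the conformal geometry. A local equivalence of distributions preserves the two foliations of the bundle of directions. Hence it preserves arcs of Jacobi curves up to projective maps. The distribution $D_0$ is the flat one \cite{BM,BH}, and its Jacobi curves are twisted cubics. So Lemma 5 and Section 2.2 yield the following.

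\begin{co}
For every nonzero polynomial $\varphi\in U$ the conformal metric (\ref{metric}) of $D_\varphi$ is not flat. It is an analytic conformal metric of signature $(3,2)$ on the quadric, its normal conformal connection reduces to $G_2$, and the point rows of $H_\varphi$ are closed null curves of it.
\end{co}

\subsection{The number of examples}

Let $U_n$ be the set of polynomials of degree less than $n$ in the interior of $U$. It is a nonempty open subset of $\R^n$.

\begin{thm}
If $n>30$, then every class of smoothly isomorphic hexagons contains $H_\varphi$ only for a meagre set of $\varphi\in U_n$. Hence there are uncountably many real analytic non-Moufang hexagons, no two of which are smoothly isomorphic.
\end{thm}

\pf Let $\cal K$ be the space of nonempty compact subsets of $\R{\bf P}^4$, with the Hausdorff metric. Fix one of our hexagons $H$. A line $N$ of $H$ together with a basis of $T_N\cL$ determines an element of $\cal K$, namely the curve $\cJ_N$ written in this basis. This is a locally Lipschitz map from the 30-dimensional frame bundle of $\cL$ to $\cal K$. Its image $\cal S$ is a countable union of compact sets of Hausdorff dimension at most 30. These sets have topological dimension at most 30 \cite[Ch.~VII]{HW}.

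Fix a basis of $T_mM/\R E_0$ at $m=(\qi,1)$. By Lemma 5 the map $\varphi\mapsto\cJ_\varphi$ is a continuous injection of $U_n$ into $\cal K$, so it is an embedding on every compact subset. If $H_\varphi$ is smoothly isomorphic to $H$, then $\cJ_\varphi\in\cal S$. All such $\varphi$ therefore lie in a countable union of compact sets of dimension at most 30. For $n>30$ these sets are nowhere dense in $\R^n$. The last assertion follows from Baire's theorem and Theorem 3. \epf

\section{Appendix}

We identify $H_0$ with the split Cayley hexagon. The split octonions are the pairs of quaternions with the product
$$
(\alpha,\beta)(\alpha',\beta')=(\alpha\alpha'+\bar\beta'\beta,\ \beta'\alpha+\beta\bar\alpha')
$$
and the norm $|\alpha|^2-|\beta|^2$. The points of the split Cayley hexagon are the null directions in the imaginary split octonions. Its lines are the 2-dimensional subspaces on which the product vanishes identically. The annihilator of a null imaginary vector, in the imaginary octonions, is 3-dimensional (see \cite{BH,VM}).

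To $(a,b)\in M$ we assign the null vectors
$$
A=(a\qi\bar a,\ b\bar a),\qquad B=(a\qj\bar a,\ b\qk\bar a).
$$
Using $\qi\qj=\qk$ and $\qk\qi=\qj$ one finds $AB=0$. So $(\R A,\ \R A+\R B)$ is a flag of the hexagon. The flow of $V$ fixes $A$ and moves $B$ around a circle, whose span together with $A$ is the annihilator of $A$. Since $A$ takes every value in $S^2\times S^3$, every flag is obtained.

The pair $(A,B)$ determines $(a,b)$ up to a common sign. The flag determines $A$ and $B$ up to sign, and $\Gamma$ realizes all four choices of signs. Hence the flag manifold is $M/\Gamma$. Finally, the flow of $E_0$ takes $(A,B)$ to
$$
(\cos t\,A+\sin t\,B,\ -\sin t\,A+\cos t\,B).
$$
Thus the orbits of $V$ are the pencils and the orbits of $E_0$ are the point rows.

\end{document}
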